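\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,url}
\usepackage[boxed,noline,linesnumbered,noend]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Pm}{\mathcal{P}_m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Universal Streaming for All Symmetric Statistics:\\ From Insertion-Only Algorithms to One Linear Sketch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A statistic of a data stream is \emph{symmetric} if it depends only on the multiset of frequencies. Braverman, Ostrovsky and Roytman asked whether one small summary, collected with no statistic in mind, can stand in for every small-space algorithm, and they built such a summary for a class of monotone frequency sums. We answer the question for all symmetric statistics. For every $s$ we give a linear sketch, of size polynomial in $s$ and in the logarithm of the input size, from which one recovers a synthetic frequency vector $\tilde x$. If any randomized $s$-bit algorithm approximates a symmetric statistic $f$ with error $\epsilon$ on \emph{insertion-only} streams, then $f(\tilde x)$ approximates $f(x)$ with error $O(\epsilon)$. Nothing is assumed about the form of $f$. Hence, for symmetric statistics, insertion-only algorithms, algorithms with deletions and linear sketches have the same power, up to a polynomial in space and a constant factor in error. We obtain a zero-one law with no exceptional class, and we also construct a summary that is universal in the same sense for sliding windows.
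\end{abstract}

\section{Introduction}

Streaming algorithms are usually built to order. One fixes a statistic, such as the number of distinct elements or the entropy. One fixes a model, in which elements are only inserted, or may also be deleted (the turnstile model), or expire from a sliding window. Then one designs a summary for that pair. Since the work of Alon, Matias and Szegedy~\cite{AMS96} this has been done many times, and two patterns have emerged. The same few summaries keep reappearing, and frequency statistics that are easy under insertions keep turning out to be easy under deletions.

Two open problems ask for an explanation. Nelson~\cite{sub30} asked which families of statistics admit a single universal sketch. Sohler~\cite{sub20} asked how the three models are related, and in particular when an insertion-only algorithm can be made to support deletions. Braverman, Ostrovsky and Roytman~\cite{BOR14} put the first question in a strong form: can a small summary serve, after the stream has passed, for every statistic that had a small-space algorithm of its own? They treated a class of sums $\sum_i G(x_i)$, where $x_i$ is the frequency of element $i$ and $G$ is non-decreasing. The later universal sketches that we know also begin by restricting the form of the statistic.

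In this paper we assume only that the statistic ignores the names of the elements. Some such assumption is necessary. The smallest name present in the stream can be maintained in logarithmic space under insertions, but it needs linear space under deletions, by a reduction from augmented indexing. We show that symmetry alone accounts for both patterns.

\subsection{Contributions and Techniques}

We prove three results.
\begin{enumerate}
\item One linear sketch replaces all $s$-bit insertion-only algorithms for all symmetric statistics, with polynomial overhead in space (Theorem~\ref{thm:main}). Its decoder does not depend on the statistic either. It outputs a synthetic data set, on which the statistic is then evaluated exactly.
\item A symmetric statistic is approximable in polylogarithmic space under insertions if and only if it is so approximable under deletions, and both are equivalent to a condition that mentions no algorithm (Theorem~\ref{thm:zeroone}). This covers every sum $\sum_iG(x_i)$ with $G\ge0$ and $G(0)=0$, including the nearly periodic ones left open in~\cite{BCWY16}.
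\item One sliding window summary replaces all $s$-bit sliding window algorithms for all symmetric statistics, again with polynomial overhead (Theorem~\ref{thm:window}).
\end{enumerate}

The results have the following limits. The polynomial has a large degree, which we do not optimize, and the error grows by a constant factor. The statistic must be defined on all inputs, so promise problems are not covered. We bound the memory used while reading the stream, including random seeds, but the decoder for item 1 is an exhaustive search.

Known conversions of streaming algorithms into linear sketches feed the algorithm large updates and later cancel them. An insertion-only algorithm cannot be used in this way. We therefore use it only through lower bounds: if no $s$-bit algorithm can distinguish a random stream with frequencies $x$ from one with frequencies $y$, then $f(x)$ is close to $f(y)$. We connect the input to the synthetic data set by a constant number of such steps.

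There are three ingredients. First, each input $x$ defines a norm on the integers, which measures how visible a change of frequency is against the background of $x$. A subset-sum argument shows that this norm is governed by a lattice of polylogarithmic dimension. Second, a small-space algorithm cannot notice when a few elements are merged or split. We use this to build, inside $x$, a reservoir of elements whose frequencies generate the lattice. Drawing on the reservoir and returning to it takes the place of deletions. A transference theorem for lattices shows that the only obstructions to such exchanges are Fourier coefficients, which a linear sketch can estimate. Third, a two-party construction and the polynomial method show that the whole input can be replaced by copies of a small sample.

\subsection{Related Work}

The closest work is~\cite{BOR14}, which builds on the zero-one law of Braverman and Ostrovsky~\cite{BO10} for increasing sums. Braverman and Chestnut~\cite{BC15} handled decreasing sums. Braverman, Chestnut, Woodruff and Yang~\cite{BCWY16} classified all sums outside a nearly periodic class, with turnstile upper bounds and insertion-only lower bounds. Universal sketches for symmetric norms appear in~\cite{BBCKY17}, and for sliding windows in~\cite{BWZ21}. Chen, Indyk and Woodruff~\cite{CIW23} estimate the multiset of frequencies with additive error, which serves statistics that are Lipschitz for that error.

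Li, Nguyen and Woodruff~\cite{LNW14} showed that turnstile algorithms for very long streams can be made linear; see also~\cite{AHLW16,HLY19}. Jiang, Liu and Yu~\cite{JLY26} recently proved this for streams of polynomial length. These theorems need no symmetry, but they start from an algorithm that already supports deletions or modular updates, and the resulting sketch depends on that algorithm. Kallaugher and Price~\cite{KP20} gave exponential separations from linear sketching on restricted streams. Feldman et al.~\cite{FMSSS10} made deterministic algorithms for order-invariant total functions mergeable, which does not provide deletions.

The components of our sketch are known. They are CountSketch~\cite{CCF02}, the subsampling of Indyk and Woodruff~\cite{IW05}, and Poisson counters as used by Wang~\cite{W24} and by Pettie and Wang~\cite{PW24}. Our contribution is the proof that they suffice. In that proof, Lemma~\ref{lem:hide} is the multi-party disjointness argument of~\cite{BJKS04,J09}. The use of subset-sum relations in Lemma~\ref{lem:frame} parallels their use in sparsifying Cayley graphs~\cite{BKLM25}. Lemma~\ref{lem:poly} combines the approximation of protocols by polynomials, in the spirit of Razborov~\cite{R03}, with a family of distributions due to Zhandry~\cite{Z13}. Lemma~\ref{lem:expire} adapts the idea of hiding information in arrival times from~\cite{DGIM02,BOR14}.

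\subsection{Roadmap}

Section~\ref{sec:prob} gives definitions and states the theorems. Sections~\ref{sec:merge}, \ref{sec:close} and~\ref{sec:resample} prove the lower bounds, for merges, small perturbations and resampling respectively. Section~\ref{sec:alg} gives the linear sketch and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:zeroone}. Section~\ref{sec:window} treats sliding windows.

\section{Notation and Problem Definition}\label{sec:prob}

Let $\N=\{0,1,\dots\}$. A stream over the universe $[n]$ has a frequency vector $x\in\N^n$ with $|x|=\sum_ix_i\le m$, where $m\ge2$. In the turnstile model this is required only of the final vector. Put $L=\lceil\log_2(4m)\rceil$. The notation $O^*$ hides a factor $L^{O(1)}$ with an absolute exponent. The letter $C$ denotes a sufficiently large absolute constant, which may differ between statements.

A \emph{profile} is a finite multiset of positive integers. We write profiles as vectors, ignoring order and zero coordinates, and $\uplus$ is the union of multisets. Let $\Pm$ be the set of profiles with $|x|\le m$. A \emph{symmetric statistic} is any map $f$ from $\Pm$ to a metric space with distance $\rho$, where infinite distances are allowed. Relative error corresponds to $\rho(a,b)=|\ln(a/b)|$, with $\rho(0,0)=0$.

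\begin{defn}[Streamable Statistic]
The statistic $f$ is $(s,\epsilon)$-streamable if some randomized one-pass algorithm with $s$ bits of memory, on every sequence of at most $m$ insertions from the universe $[3m]$, outputs a point within distance $\epsilon$ of $f(x)$ with probability at least $2/3$. The algorithm may be non-uniform, and its random bits are free.
\end{defn}

For sliding windows we use the timestamp-based model. Any number of elements may arrive in a time step, and they are read one at a time. The window consists of the last $m$ steps and never holds more than $m$ elements. We call $f$ \emph{$(s,\epsilon)$-window-streamable} if an algorithm as above gives the same guarantee for the window at each fixed time.

Write $\e(\alpha)=\exp(2\pi\ii\alpha)$, and let $\{\alpha\}\in[-\frac12,\frac12)$ be $\alpha$ minus its nearest integer. Then $4|\{\alpha\}|\le|1-\e(\alpha)|\le2\pi|\{\alpha\}|$.

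\begin{defn}[Norm of a Profile]
For a profile $x$, a real $\theta$ and an integer $v$, let
$$\psi_x(\theta)=\sum_i(1-\e(\theta x_i)),\qquad \Phi_x(\theta)=1+\sum_i|1-\e(\theta x_i)|^2,\qquad \|v\|_x=\max_\theta\frac{|1-\e(\theta v)|}{\sqrt{\Phi_x(\theta)}}.$$
For an integer vector $y$, let $\|y\|_x^2=\sum_i\|y_i\|_x^2$. For multisets of integers $y,z$, let $W_x(y,z)$ be the minimum of $\|y-z\|_x$ over all ways to order them and pad them with zeros.
\end{defn}

Both $\|\cdot\|_x$ and $W_x$ satisfy the triangle inequality. We have $\Phi_x=1+2\,\mathrm{Re}\,\psi_x$, and $\psi_x$ is $2\pi m$-Lipschitz. If $x$ consists of $N$ ones, then $\|v\|_x$ has order $\min(1,|v|/\sqrt N)$, the usual scale for heavy hitters. If all entries of $x$ are even, then every odd $v$ has norm $2$, however large those entries are.

\begin{defn}[Matching]
A profile $z$ $\gamma$-matches the pair $(x,y)$ if $|z|=|x|$, $W_x(z,y)\le\gamma$, and $|\psi_z(\theta)-\psi_x(\theta)|\le\gamma\Phi_x(\theta)$ for all $\theta$. It is $\gamma$-close to $x$ if it $\gamma$-matches $(x,x)$.
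\end{defn}

In either case $\Phi_z=(1\pm2\gamma)\Phi_x$, so the norms of $x$ and $z$ nearly agree.

\begin{defn}[Resample]
A $K$-plan for $x$ gives each entry a rate $p_i\in\{1,\frac12,\frac14,\dots\}$ such that either $p_i=1$ or
$$K\|x_i\|_x^2\le p_i\le\min\{1/K,\ 64K\|x_i\|_x^2\}.$$
Its resample $y$ contains, independently for each $i$, exactly $1/p_i$ copies of $x_i$ with probability $p_i$, and none otherwise. We write $K(\gamma)$ for the least power of two above $\gamma^{-250}$.
\end{defn}

\begin{defn}[Tractability]
A family of statistics $f:\Pm\to[0,\infty)$, one for each $m$, is tractable if for every $k$, all sufficiently large $t$ satisfy the following with $\gamma=L^{-t}$. For all $m$, all $x\in\Pm$ and every $K(\gamma)$-plan for $x$, with probability at least $0.8$ over the resample $y$, every $z$ that $\gamma$-matches $(x,y)$ has $f(z)=(1\pm L^{-k})f(x)$.
\end{defn}

Our main result is the following.

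\begin{thm}\label{thm:main}
For all $n,m$ and $s\ge L$ there is a randomized linear sketch that uses $s^{O(1)}+O(\log n)$ bits, including its seed, and a decoder that outputs a profile $\tilde x\in\Pm$, with the following property. For every $x\in\N^n$ with $|x|\le m$, every $\epsilon\ge0$ and every $(s,\epsilon)$-streamable statistic $f$,
$$\Pr[\rho(f(\tilde x),f(x))\le C\epsilon]\ge0.8 .$$
\end{thm}

Following~\cite{BOR14}, say that a family $f$ is in {\sf STREAM-POLYLOG} for a given model if, for every $k$, it can be $(1\pm L^{-k})$-approximated in that model with $\log^{O(1)}(nm)$ bits and success probability $2/3$, for all $n$ and $m$.

\begin{thm}\label{thm:zeroone}
For a family $f$ of non-negative symmetric statistics, the following are equivalent: (i) $f$ is in {\sf STREAM-POLYLOG} for insertion-only streams; (ii) it is so for turnstile streams; (iii) it is so for linear sketches; (iv) $f$ is tractable.
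\end{thm}

\begin{thm}\label{thm:window}
For all $n,m$ and $s\ge L$ there is a sliding window algorithm that uses $s^{O(1)}+O(\log n)$ bits and outputs a profile $\tilde x$ on request. At each fixed time, if $x$ is the profile of the window and $f$ is $(s,\epsilon)$-window-streamable, then $\tilde x\in\Pm$ and $\rho(f(\tilde x),f(x))\le C\epsilon$ with probability at least $0.8$.
\end{thm}

A sliding window algorithm is in particular an insertion-only algorithm. So for symmetric statistics it also yields a turnstile algorithm. The converse fails already for the exact value of $|x|$~\cite{DGIM02}.

\section{Lower Bounds for Merging Elements}\label{sec:merge}

In Sections~\ref{sec:merge}--\ref{sec:resample} we fix an $(s,\epsilon)$-streamable statistic $f$, with $s\ge L$. Run a constant number of copies of its algorithm, return an output that is within $2\epsilon$ of more than half of the outputs, and keep a counter. After changing $s$ and $\epsilon$ by constant factors, we may thus assume that the failure probability is at most $0.001$ and that the state determines the number of insertions so far.

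We write $x\approx y$ if $\rho(f(x),f(y))=O(\epsilon)$ with an absolute constant. We will chain only a bounded number of these relations. If two random streams have profiles $x$ and $y$, and the laws of the outputs are at total variation distance at most $1/2$, then $x\approx y$.

\begin{lem}\label{lem:hide}
Let $t$ be a power of two. Each of $t$ players holds one row of a $t\times u$ Boolean matrix $X$, and they run a deterministic protocol whose transcript $\Pi$ has at most $ts$ bits. In each column independently, a uniformly random owner receives a uniform bit and the other players receive $0$. A uniformly random column $\iota$ is then overwritten with zeros (mode 0) or with ones (mode 1). The laws of $(\iota,\Pi)$ in the two modes are at total variation distance at most $3t\sqrt{s/u}$.
\end{lem}

\begin{proof}
Consider the matrix before overwriting, with owners $O$ and bits $\xi_a$. The bits are independent given $O$, so $\sum_aI(\Pi;\xi_a\mid O)\le ts$. Fix a column $a$ and the owners of the other columns, whose bits now act as private coins. For $A\subseteq[t]$, let $\Pi_A$ be the law of the transcript when column $a$ is the indicator of $A$. Put $g(A)=h^2(\Pi_\emptyset,\Pi_A)$, where $h^2(P,P')=\frac12\|\sqrt P-\sqrt{P'}\|_2^2$. We use two facts from~\cite{BJKS04}. The information about $\xi_a$ when its owner is $p$ is at least $g(\{p\})$. Also, by cut and paste, $h^2(\Pi_A,\Pi_B)=g(A\cup B)$ for disjoint $A,B$.

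Euclidean vectors satisfy $\sum_{1\le i<j\le k}\|v_i-v_j\|^2\le k\sum_{i}\|v_i-v_0\|^2$. So any partition $A_1,\dots,A_k$ of $[t]$ has $\sum_{i<j}g(A_i\cup A_j)\le k\sum_ig(A_i)$. For even $k$, averaging over perfect matchings gives a way to pair up the parts that multiplies $\sum_ig(A_i)$ by at most $k/(k-1)$. Doing this for $k=t,t/2,\dots,2$ gives $g([t])\le4\sum_pg(\{p\})$. Hence the average of $g([t])$ over $a$ and the owners is at most $4t^2s/u$. Finally, total variation distance is at most $\sqrt2\,h$.
\end{proof}

The first application merges small groups of arbitrary entries.

\begin{lem}\label{lem:merge}
Let the entries of a profile $w$ be divided into $u\ge10^7sL^2$ blocks, and each block into groups of at most $L$ entries, possibly empty. For each block $a$, let $z^a$ be a non-negative integer vector with $|w|+|z^a|\le m$ and with a distinct marked coordinate for each group of that block. Obtain $y^a$ from $w\uplus z^a$ by deleting block $a$ and adding the sum of each of its groups to the marked coordinate of that group. Then $w\uplus z^a\approx y^a$ for at least $99\%$ of the blocks $a$.
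\end{lem}

\begin{proof}
Give each entry of $w$ a private label and each non-empty group a shared label. Take a power of two $t\in[L,2L)$ and draw $X,\iota$ as in Lemma~\ref{lem:hide}. The players run the algorithm in turn, with its coins fixed, and pass on its state. For each group of each block $a$, player $p$ inserts the $p$th entry of the group, if there is one. It is placed on the shared label if $X_{pa}=1$, and on its private label otherwise. Afterwards we insert $z^\iota$, with the marked coordinates of non-empty groups on their shared labels and all other coordinates on fresh labels. The profile is $w\uplus z^\iota$ in mode 0 and $y^\iota$ in mode 1. By Lemma~\ref{lem:hide}, the distance between the output laws is at most $0.002$ on average over $\iota$. Apply Markov's inequality.
\end{proof}

The second application lets many copies of a few values act as a reservoir. Given positive integers $b_1,\dots,b_d$ and $R\in\N^d$, let $[R]$ be the profile with $R_j$ copies of $b_j$ for each $j$. A \emph{lift} of an integer $v$ is a vector $c\in\Z^d$ with $\ip cb=v$. Put $Q=10^6sL^6$.

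\begin{lem}\label{lem:reservoir}
Let $d\le L^2$, let $y,z$ be non-negative integer vectors with $|y\uplus[R]|\le m$, and let $c_i$ be a lift of $z_i-y_i$. If $\sum_ic_{ij}^2\le R_j/(2Q)$ for every $j$, then $y\uplus[R]\approx z\uplus[R-\sum_ic_i]$.
\end{lem}

\begin{proof}
Suppose first that all $c_{ij}\ge0$, and assume only that $\sum_ic_{ij}^2\le R_j/Q$. Give each coordinate with $z_i>0$ a \emph{target} label. For each $j$ and each power of two $t$, let $I_{jt}$ be the set of $i$ such that $t$ occurs in the binary expansion of $c_{ij}$. The stream has one phase for each non-empty $I_{jt}$, so there are at most $L^3$ phases.

The phase $(j,t)$ has $u=Qt^2/2$ slots, each of which is a list of $|I_{jt}|$ labels. Draw $X,\iota$ as in Lemma~\ref{lem:hide}. Slot $\iota$ lists the targets of $I_{jt}$, and the other slots list fresh labels. A \emph{packet} on a list consists of $b_j$ insertions of each label in it. In turn, each player $p$ puts a packet on every slot $a$ with $X_{pa}=1$. We then add packets on fresh lists of the same length until the phase has exactly $Qt^2$ packets.

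The phases use $Q\sum_tt^2|I_{jt}|\le R_j$ pieces of size $b_j$. After the last phase we insert the unused part of $[R]$ on fresh labels, and $y$ on the targets. At most $3m$ labels are involved, and we name them by a uniformly random injection into $[3m]$. If all phases are in mode 0, the profile is $y\uplus[R]$. If all are in mode 1, it is $z\uplus[R-\sum_ic_i]$.

Switch the phases to mode 1 one at a time, starting from the last. When a phase is switched, the earlier phases are in mode 0, so their stream contains no target. Condition on that stream and on the coins of the algorithm. The names in the $u$ slots are then uniformly random distinct unseen names, independent of $(X,\iota)$. Condition on them too. The $t$ states passed on by the players form a transcript as in Lemma~\ref{lem:hide}. The rest of the stream is generated, by the same rule in both modes, from $\iota$, fresh randomness, and the number of packets so far. That number is determined by the last state. So each switch moves the output law by at most $3\sqrt{2s/Q}$, and all switches together move it by less than $1/2$.

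In general, split $c_i=c_i^+-c_i^-$ into positive and negative parts, and let $R'=R-\sum_ic_i\ge R/2$. Apply the first case to $y\uplus[R]$ with the lifts $c_i^+$, and to $z\uplus[R']$ with the lifts $c_i^-$. Both applications lead to the same profile.
\end{proof}

\section{Lower Bound for Close Profiles}\label{sec:close}

In this section we show that $f$ is nearly constant on profiles close to $x$. We begin with the values $b_j$ that will fill the reservoir.

\begin{defn}[Frame]
Split a non-empty profile $w\in\Pm$ into layers $B_1,B_2,\dots$, where $B_k$ is a maximal collection of the remaining entries whose subset sums are all distinct. The frame of $w$ lists the entries $b_1,\dots,b_d$ of the layers $B_1,B_2,B_4,B_8,\dots$, and gives $b_j$ a weight $r_j$ equal to the index of its layer. For $c,\phi\in\R^d$, put $|c|_r^2=\sum_jc_j^2/r_j$ and $|\phi|_*^2=\sum_jr_j\phi_j^2$.
\end{defn}

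Since $2^{|B_k|}\le m+1$, a layer has at most $L$ entries, and $d\le L^2$. By maximality, every entry in layer $k$ or later is a combination of $B_k$ with coefficients in $\{0,\pm1\}$.

Let $\Lambda=\{c\in\Z^d:\ip cb=0\}$ and $\Gamma=\Z^d+\R b$. Since $\Lambda$ is a direct summand of $\Z^d$, the set $\Gamma$ consists of exactly those $\phi$ for which $\ip\phi\cdot$ is integral on $\Lambda$. We say that $\phi$ \emph{represents} $\theta$ if $\phi-\theta b\in\Z^d$. In that case, for every lift $c$ of $v$,
\begin{equation}\label{eq:lift}
\e(\theta v)=\e(\ip\phi c),\qquad |1-\e(\theta v)|\le2\pi|\phi|_*|c|_r .
\end{equation}

We use a theorem of H{\aa}stad~\cite{H88}: for a full-rank lattice in a $k$-dimensional Euclidean space and a point $\xi$ at distance $\Delta$ from it, some non-zero dual vector $\phi$ has $|\{\ip\phi\xi\}|\ge\Delta\|\phi\|/(6k^2+1)$.

\begin{lem}\label{lem:transfer}
Let $\alpha\le1/20$ and $\xi\in\R^d$. If $|\{\ip\phi\xi\}|\le\alpha(1+|\phi|_*)$ for all $\phi\in\Gamma$, then $|\xi-\lambda|_r=O^*(\alpha)$ for some $\lambda\in\Lambda$.
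\end{lem}

\begin{proof}
We claim that $|\{\ip\phi\xi\}|\le3\alpha|\phi|_*$ on $\Gamma$. This is clear if $|\phi|_*\ge1$ or $\phi=0$. Otherwise let $k=\lceil1/|\phi|_*\rceil$. For all $l\le k$, the hypothesis gives $|\{l\ip\phi\xi\}|\le3\alpha<1/4$. By induction $\{k\ip\phi\xi\}=k\{\ip\phi\xi\}$, and the claim follows.

Taking for $\phi$ a tiny multiple of $b$ shows that $\xi$ is within $3\alpha$ of a point $\xi'$ in the span of $\Lambda$. Thus $|\{\ip\phi{\xi'}\}|\le6\alpha|\phi|_*$ on $\Gamma$. Each dual vector of $\Lambda$, for the Euclidean norm $|\cdot|_r$, acts as some $\phi\in\Gamma$ with $|\phi|_*$ equal to its length. By H{\aa}stad's theorem, $\xi'$ is within $6\alpha(6d^2+1)$ of $\Lambda$.
\end{proof}

\begin{lem}\label{lem:frame}
The frame of $w$ has the following properties.
\begin{enumerate}
\item[(a)] Each entry of layer $k$ has a lift $c$ with $|c|_r^2\le2L/k$. These bounds sum to $O^*(1)$ over all entries.
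\item[(b)] $\Phi_w(\theta)=O^*(1+|\phi|_*^2)$ whenever $\phi$ represents $\theta$. For $\phi_j=\{\theta b_j\}$ we also have $|\phi|_*^2=O^*(\Phi_w(\theta))$.
\item[(c)] $\|v\|_w=O^*(|c|_r)$ for every lift $c$ of $v$. In particular, $\|w\|_w=O^*(1)$.
\item[(d)] If $\|v\|_w\le L^{-C}$, then $v$ has a lift $c$ with $|c|_r=O^*(\|v\|_w)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), express the entry in the layer whose index is the power of two in $(k/2,k]$. The first part of (b) follows from (a) and~\eqref{eq:lift}. For the second part, $b_j$ is a signed sum of entries of $B_k$ for each $k\le r_j$. Therefore $|1-\e(\theta b_j)|^2\le L\sum_{v\in B_k}|1-\e(\theta v)|^2$. Summing over $k$ gives $16r_j\{\theta b_j\}^2\le L\Phi_w(\theta)$, and we then sum over $j$. Part (c) follows from~\eqref{eq:lift} and the second part of (b).

For (d), let $g=\gcd(b_1,\dots,b_d)$. It divides every entry of $w$, so $\Phi_w(k/g)=1$ for all integers $k$. As $\|v\|_w<1$, this forces $g\mid v$. So $v$ has some lift $\xi$. If $\phi$ represents $\theta$, then
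$$|\{\ip\phi\xi\}|=|\{\theta v\}|\le\|v\|_w\sqrt{\Phi_w(\theta)}=O^*(\|v\|_w)(1+|\phi|_*).$$
Take $c=\xi-\lambda$, with $\lambda$ given by Lemma~\ref{lem:transfer}.
\end{proof}

The next lemma explains the role of $\psi$. If a perturbation nearly preserves $\psi$, it can be carried out with no net use of the reservoir.

\begin{lem}\label{lem:balance}
Use the frame of $w$. Let $y,z$ be non-negative integer vectors with $\Phi_y\le2\Phi_w$.
\begin{enumerate}
\item[(a)] If $c_i$ lifts $z_i-y_i$, $E^2=\sum_i|c_i|_r^2\le1$, and $\phi$ represents $\theta$, then
$$\Big|\psi_z(\theta)-\psi_y(\theta)+2\pi\ii\Big\langle\phi,\sum_ic_i\Big\rangle\Big|=O^*(E)(1+|\phi|_*^2).$$
\item[(b)] Suppose that $|y|=|z|\le m$, $\|z-y\|_w\le\gamma$ and $|\psi_z-\psi_y|\le\gamma\Phi_w$, where $\gamma\le L^{-C}$. After appending zero coordinates to $y$ and $z$, there are lifts $c_i$ of $z_i-y_i$ with $\sum_ic_i=0$ and $\sum_i|c_i|_r^2=O^*(\gamma)$.
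\end{enumerate}
\end{lem}

\begin{proof}
For (a), we have
$$\psi_z(\theta)-\psi_y(\theta)=\sum_i(1-\e(\ip\phi{c_i}))-\sum_i(1-\e(\theta y_i))(1-\e(\ip\phi{c_i})).$$
The first sum is $-2\pi\ii\ip\phi{\sum_ic_i}+O(E^2|\phi|_*^2)$. By Cauchy--Schwarz, the second is $O(E|\phi|_*\sqrt{\Phi_y(\theta)})$. Now use Lemma~\ref{lem:frame}(b).

For (b), start with the lifts of Lemma~\ref{lem:frame}(d), for which $E=O^*(\gamma)$. Their sum $\Delta$ lies in $\Lambda$, because $|y|=|z|$. By (a) and Lemma~\ref{lem:frame}(b), $|\ip\phi\Delta|=O^*(\gamma)(1+|\phi|_*^2)$ for all $\phi\in\Gamma$. Since $|\{a\}|\le\sqrt{|a|}$, Lemma~\ref{lem:transfer} applies to $2^{-k}\Delta$ for each $k\ge0$. It shows that the point $\lambda_k\in\Lambda$ nearest to $2^{-k}\Delta$ is at distance $O^*(\sqrt{2^{-k}\gamma})$ from it.

We have $\lambda_0=\Delta$. We also have $\lambda_L=0$, since $|\Delta|_r\le\sqrt{2m}$ and non-zero integer vectors have length at least $1/\sqrt m$. Thus
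$$\Delta=\sum_{k<L}2^k(\lambda_k-2\lambda_{k+1}),\qquad|\lambda_k-2\lambda_{k+1}|_r^2=O^*(2^{-k}\gamma).$$
For each $k<L$, append $2^k$ zero coordinates and give each of them the lift $2\lambda_{k+1}-\lambda_k$ of zero.
\end{proof}

A profile need not contain any repeated value. We now show that a reservoir can always be created.

\begin{lem}\label{lem:make}
Use the frame of $w$. Let $u\ge10^7sL^2$ and $R_j=\lfloor r_j/(2Lu)\rfloor$. There are profiles $w^a=(w\setminus P^a)\uplus N^a\uplus[R]$, for $a\in[u]$, with $P^a\subseteq w$ and $|w^a|=|w|$, such that:
\begin{enumerate}
\item[(a)] $\|P^a\uplus N^a\uplus[R]\|_w^2=O^*(1/u)$ and $|\psi_{w^a}-\psi_w|=O^*(1/u)\Phi_w$;
\item[(b)] for every $z$ with $|w|+|z|\le m$, we have $w\uplus z\approx w^a\uplus z$ for at least $98\%$ of the $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Assign $uR_j$ layers with indices in $(r_j/2,r_j]$ to each $b_j$, using no layer twice. This is possible because at most $L$ of the $b_j$ share a weight. Divide the assigned layers into $u$ blocks, each with $R_j$ layers for every $j$. For a layer $B_k$ assigned to $b_j$, choose disjoint $P_k,N_k\subseteq B_k$ with $b_j=\sum P_k-\sum N_k$. To form $w^a$, do the following for each layer in block $a$: remove $P_k$, add a second copy of $N_k$, and add one copy of $b_j$.

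A block has at most $r/(2u)$ layers with indices in $(r/2,r]$. Each of them involves $O(L)$ values of squared norm $O^*(1/r)$, by Lemma~\ref{lem:frame}. This gives the first bound in (a). The identity
$$(1-\e(\alpha))+(1-\e(\alpha'))-(1-\e(\alpha+\alpha'))=(1-\e(\alpha))(1-\e(\alpha'))$$
shows that replacing either $P_k$ or $N_k\uplus\{b_j\}$ by their common sum changes $\psi$ by $O^*(1/r)\Phi_w$. This gives the second bound.

For (b), let $y^a$ be $w\uplus z$ with each $P_k$ of block $a$ replaced by its sum. Lemma~\ref{lem:merge}, with the groups $P_k$ and with marked coordinates equal to zero, gives $w\uplus z\approx y^a$ for $99\%$ of the $a$. Next, every $w^a$ contains the groups $N_k$ of all blocks. Apply the lemma to these groups, marking the new copies of the $b_j$. This gives $w^a\uplus z\approx y^a$ for $99\%$ of the $a$.
\end{proof}

For $R_j=\lfloor r_j/(2Lu)\rfloor$, the hypothesis of Lemma~\ref{lem:reservoir} holds whenever
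\begin{equation}\label{eq:cap}
\sum_i|c_i|_r^2\le\frac1{8LuQ}.
\end{equation}
Indeed, the integer $\sum_ic_{ij}^2$ is then at most $r_j/(8LuQ)$. If it is non-zero, then $r_j\ge2Lu$, and so $R_j\ge r_j/(4Lu)$.

\begin{thm}\label{thm:close}
If $\gamma\le s^{-C}$ and $z$ is $\gamma$-close to $x\in\Pm$, then $z\approx x$.
\end{thm}

\begin{proof}
We may assume that the profiles are non-empty. Let $\gamma_1=s^{-C_1}$, $u=s^{C_2}$ and $\gamma\le s^{-C_3}$, where $C_1$ is a large constant and each later constant is large in terms of the previous one.

\emph{Profiles with a large common part.} Suppose that $y=w\uplus y'$ and $z=w\uplus z'$ satisfy
\begin{equation}\label{eq:common}
|y|=|z|\le m,\qquad\|y'\uplus z'\|_y\le\gamma_1,\qquad|\psi_y-\psi_z|\le\gamma_1\Phi_y .
\end{equation}
Then $\Phi_y-\Phi_w\le\gamma_1^2\Phi_y$, so $\Phi_y\le2\Phi_w$ and $w$ is non-empty. List $y'$ and $z'$ on disjoint coordinates. Lemma~\ref{lem:balance}(b) gives lifts of their differences, in the frame of $w$, with sum zero and total squared length $O^*(\gamma_1)$. Apply Lemma~\ref{lem:make} with $10^7sL^2$ blocks, and choose an $a$ that works for both $y'$ and $z'$. The lifts satisfy~\eqref{eq:cap} for this number of blocks. So Lemma~\ref{lem:reservoir} gives the middle step in
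$$y\approx w^a\uplus y'\approx w^a\uplus z'\approx z .$$

\emph{The general case.} Order $x$ and $z$ so that $\|z-x\|_x\le\gamma$. In the frame of $x$, Lemma~\ref{lem:frame}(d) gives lifts $c_i$ of $z_i-x_i$ with total squared length $O^*(\gamma^2)$. Lemma~\ref{lem:make}, now with $u$ blocks, gives $x\approx x^a=(x\setminus P^a)\uplus N^a\uplus[R]$ for some $a$. Let $I$ be the set of coordinates of $P^a$. By~\eqref{eq:cap} and Lemma~\ref{lem:reservoir},
$$x^a\approx z^a:=(z_i)_{i\notin I}\uplus N^a\uplus[R'],\qquad R'=R-\sum_{i\notin I}c_i\le2R .$$
Regard each copy of $b_j$ that is created or destroyed in this step as a coordinate whose lift is plus or minus the $j$th unit vector. The lifts describing the change from $x^a$ to $z^a$ then sum to zero, and their total squared length at most doubles. Lemmas~\ref{lem:balance}(a) and~\ref{lem:frame}(b) give $|\psi_{z^a}-\psi_{x^a}|=O^*(\gamma)\Phi_x$. Hence $|\psi_{z^a}-\psi_z|=O^*(\gamma+1/u)\Phi_x$.

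The profiles $z$ and $z^a$ have equal sums and share the part $(z_i)_{i\notin I}$. Their other entries have total squared norm $O^*(\gamma^2+1/u)$, by Lemma~\ref{lem:make}(a). Since $\Phi_z\ge\Phi_x/2$, this pair satisfies~\eqref{eq:common}. So $z\approx z^a\approx x^a\approx x$.
\end{proof}

\section{Lower Bound for Resampled Profiles}\label{sec:resample}

A resample is in general far from $x$. For instance, $x$ may have polynomially many distinct values, while the resample has few. So we need a lower bound of a different kind. We first state it for an abstract two-party problem.

\begin{lem}\label{lem:poly}
Let $0<\eta<1$ and $D=\lceil10s/\eta\rceil$. Consider at most $J$ cells, each with its own finite set $\Omega$, permutations $\pi_1,\dots,\pi_M$ of $\Omega$, and integer $\tau\ge5000JD^4$. In each cell independently, draw a map $\kappa:[M]\to[M]$. In experiment 0 it is a uniform permutation. In experiment 1 it is a uniform map $[M]\to[\tau]$, followed by a uniform injection of the image into $[M]$. Independently for each position $k\in[M]$, Alice receives a uniform $\omega_k\in\Omega$. Bob receives $\pi_{\kappa(k)}(\omega_k)$ with probability $1-\eta$, and a fresh uniform element otherwise. If Alice sends $s$ bits to Bob, then his acceptance probabilities in the two experiments differ by at most $0.01$.
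\end{lem}

\begin{proof}
Fix the coins of the protocol. Let $A_\mu$ be the indicator that Alice sends $\mu$, and $B_\mu$ the indicator that Bob accepts on receiving $\mu$. Inner products are taken under the uniform measure. For a set $S$ of positions, taken from all cells, let $A_\mu^S$ and $B_\mu^S$ be the Efron--Stein components. That is, apply the averaging operator at each position outside $S$, and the identity minus that operator at each position in $S$. Permutations commute with averaging, so the acceptance probability given the maps $\kappa$ is
$$F(\kappa)=\sum_\mu\sum_S(1-\eta)^{|S|}\ip{A_\mu^S}{U_SB_\mu^S},$$
where $U_S$ is an isometry that depends only on the values of $\kappa$ on $S$. By orthogonality and Cauchy--Schwarz, the terms with $|S|>D$ contribute at most $2^s(1-\eta)^D\le0.001$. Let $F_D$ be the sum of the other terms, so that $|F_D|\le2$.

Switch one cell at a time from experiment 0 to experiment 1, and regard its $\tau$ as a variable. The probability that $\kappa$ takes prescribed values on $k$ positions, with $l$ distinct values among them, is
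$$\frac{\tau(\tau-1)\cdots(\tau-l+1)}{\tau^k}\cdot\frac1{M(M-1)\cdots(M-l+1)}.$$
This is a polynomial in $1/\tau$ of degree at most $k$, and its value at $0$ is the probability for a uniform permutation. Hence $\E F_D=G(1/\tau)$ for a polynomial $G$ of degree at most $D$, and $G(0)$ is the value before the switch. Moreover, $|G(1/\tau)|\le2$ for all positive integers $\tau$.

Let $\tau_0=2D^2$, and let $H$ be the maximum of $|G|$ on $[0,1/\tau_0]$. Markov's inequality for polynomials gives $|G'|\le2D^2\tau_0H$ there. Every point of this interval is within $1/(2\tau_0^2)$ of some $1/\tau$ in it. So $H\le2+H/2$, and $|G'|\le16D^4$. Each switch therefore changes $\E F_D$ by at most $16D^4/\tau\le0.004/J$.
\end{proof}

\begin{thm}\label{thm:resample}
Let $\gamma\le s^{-C}$, let $x\in\Pm$, and let $y$ be the resample of a $K(\gamma)$-plan for $x$. With probability at least $0.95$, some profile $(\gamma/10)$-matches $(x,y)$, and every profile $z$ that $\gamma$-matches $(x,y)$ satisfies $z\approx x$.
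\end{thm}

\begin{proof}
We encode the two experiments as insertion-only streams. The first will have a profile close to $x$, and the second a profile that matches $(x,y)$.

\paragraph{Cells:} Put $K=K(\gamma)$ and
$$\beta=\gamma^3,\quad h=\lceil\beta^{-2}\rceil,\quad q=h^3,\quad\eta=\beta/q^2,\quad\delta=1/(20qL),\quad D=\lceil10s/\eta\rceil .$$
Group the entries with $p_i<1$ into cells according to $p_i$ and $\lfloor\log_{1+\delta}x_i\rfloor$. Taking $\theta=1/(2x_i)$ shows that $\|x_i\|_x^2\ge4/(4m+1)$. So there are $O(L)$ rates, and at most $J=O(L^2/\delta)$ cells. For a cell with $N$ entries and rate $p$, let $\sigma=p/K$. Its entries have squared norm between $\sigma/64$ and $\sigma$, so by Lemma~\ref{lem:frame}(c),
\begin{equation}\label{eq:mass}
\sum_{\text{cells}}N\sigma=O^*(1).
\end{equation}
Call a cell \emph{large} if $Np\ge T:=10^4hJD^4$. We have $J\le\gamma^{-19}$ and $T\le\gamma^{-186}$, so the small cells contribute at most $JT/K\le\beta$ to~\eqref{eq:mass}. Alice inserts the small cells, and the entries of rate $1$, unchanged.

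Fix a large cell, and let $v_0$ be its least entry. Among the differences $x_i-v_0\in[0,\delta v_0]$, choose a maximal family $g=(g_1,\dots,g_\ell)$ with distinct subset sums. Then $\ell\le L$ and $\|g_l\|_x\le2\sqrt\sigma$. Writing $V(c)=v_0+\ip cg$, each entry of the cell is $V(c_i)$ for some $c_i\in\{0,\pm1\}^\ell$. Let $\Sigma=\sum_ic_i$.

\paragraph{The permutations:} Round $h\Sigma/N$ to an integer vector $S$. Call a matrix in $\{0,\pm1\}^{h\times\ell}$ \emph{balanced} if its column sums are $S$, and fix one such matrix $P_0$. Split the $c_i$ at random into $M=\lfloor N/h\rfloor$ batches of $h$ rows, leaving fewer than $h$ rows over. Turn the $k$th batch into a balanced matrix $P_k$ by as few unit changes as possible. The expected number of changes is at most $L(\sqrt h+1)$ per batch.

Let $P^{(t)}$ denote $P$ with its rows rotated by $t\in\Z_h$. The $h$ rotations of $P_k-P_0$ sum to zero. Therefore every orbit of the map
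$$(U,t)\mapsto\big(U+P_k^{(t)}-P_0^{(t)},\ t+1\big)$$
on $\Z^{h\times\ell}\times\Z_h$ has length $h$. Let $\Omega=\{-q,\dots,q\}^{h\times\ell}\times\Z_h$. Let $\pi_k$ follow this map on the orbits contained in $\Omega$, and fix all other points of $\Omega$. Along an orbit each coordinate moves by at most $2h$, so the fraction of fixed points is at most $2h^2L/q\le\beta$. Put $\tau=\lfloor Mp\rfloor$, which is at least $5000JD^4$. For every choice of the batches, this is an instance of Lemma~\ref{lem:poly}.

\paragraph{The streams:} Alice and Bob form $N\times\ell$ matrices $A$ and $A'$. If they hold $(U,t)$ and $(U',t')$ at position $k$, then the $k$th block of $h$ rows is $P_0^{(t)}-U$ in $A$ and $U'$ in $A'$. The leftover rows are zero. Alice then corrects her column sums to $\Sigma$, and Bob corrects his to $0$. Each spreads the correction of a column as evenly as possible over its $N$ entries. All entries remain at most $3q$ in absolute value.

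Each row $i$ has its own label. Alice inserts it $\lceil v_0/2\rceil+\ip{A_i}g$ times, and Bob inserts it $\lfloor v_0/2\rfloor+\ip{A'_i}g$ times. These counts are non-negative because $3qL\delta v_0\le v_0/2$. Each player's stream depends only on $x$ and on that player's input. The final frequencies are $V(A_i+A_i')$. Let $z^0$ and $z^1$ be the resulting profiles in the two experiments. Since $A+A'$ has column sums $\Sigma$, both have sum $|x|$.

\paragraph{Distance from $x$ and $y$:} Define the \emph{ideal matrix} of the cell as follows. Its $k$th block is the original batch $\kappa(k)$, rotated by Alice's $t$, and its last rows are the leftover $c_i$. The squared Frobenius distance from $A+A'$ to the ideal matrix has expectation $O^*(\beta N)$. There are five sources of difference:
\begin{itemize}
\item Balancing the batches costs $O^*(M\sqrt h)$.
\item Fixed points have probability at most $\beta$ and cost $O(L)$ per row.
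\item Bob's noise has probability $\eta$ and costs $O(Lq^2)$ per row.
\item The leftover rows cost at most $hL$.
\item A column correction $a$ costs at most $|a|+a^2/N$. Each player's input is uniform, so $\E a^2=O(q^2N+(N/h+h)^2)$. This is $O(\beta^2N^2)$, since $N\ge T$.
\end{itemize}

In experiment 0, the ideal rows are exactly the $c_i$. In experiment 1, extend the injection that defines $\kappa$ uniformly to all of $[\tau]$. It selects $\tau$ batches, whose union is a uniform subset of the cell of size $\tau h=Np\pm2h$. Add or delete random entries to reach an independently drawn $\mathrm{Bin}(N,p)$ size. The result is an independent sample of rate $p$, and we use it for $y$. Each selected batch occurs $\mathrm{Bin}(M,1/\tau)$ times, and $M/\tau=(1+O(1/\tau))/p$. So the expected number of rows in which the ideal matrix and this part of $y$ differ, as multisets, is
$$O\Big(\frac{\sqrt{Np}+h}p+Np\Big(\frac1{\sqrt p}+\frac1{\tau p}\Big)\Big)=O(\beta N).$$
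Outside the large cells we draw $y$ independently. Its small cells have expected total squared norm at most $\beta$. Since $\|V(c)-V(c')\|_x^2=O^*(\sigma)\|c-c'\|_2^2$, summing with~\eqref{eq:mass} shows that $W_x(z^0,x)^2$ and $W_x(z^1,y)^2$ have expectation $O^*(\beta)$.

\paragraph{Control of $\psi$:} In each large cell write
$$1-\e(\theta V(c))=-2\pi\ii\Big(\{\theta v_0\}+\sum_lc_l\{\theta g_l\}\Big)+G_\theta(c).$$
Taylor's theorem gives $|G_\theta(c)|=O^*(\sigma)(1+\|c\|_2^2)\Phi_x(\theta)$. The affine term has the same sum over the rows of $A+A'$ as over the $c_i$. So only $G_\theta$ contributes to $\psi_{z^0}-\psi_x$ and to $\psi_{z^1}-\psi_x$.

Replace the actual rows by the ideal rows, and in experiment 1 replace these by the rows of $y$. An integer row $c$ that differs from its ideal row $c'$ has $1+\|c\|_2^2+\|c'\|_2^2=O^*(\|c-c'\|_2^2)$. Hence the estimates above show that these replacements change the total of $G_\theta$ by at most $Y\Phi_x(\theta)$ for all $\theta$, where $\E Y=O^*(\beta)$. In experiment 0 nothing else remains.

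In experiment 1, what remains is $\sum_i(\chi_i/p_i-1)G_\theta(c_i)$, summed over the large cells, where $\chi_i$ indicates that $i$ is sampled. After division by $\Phi_x(\theta)$, the terms are independent, centered and bounded by $O^*(1/K)$. By~\eqref{eq:mass}, their total variance is $O^*(1/K)$. Let $\Theta\subset[0,1]$ be a grid of $O(m/\gamma)$ points with spacing at most $\gamma/(10^4m)$. By Bernstein's inequality, the sum is at most $\beta\Phi_x(\theta)$ in absolute value on all of $\Theta$, except with probability $0.001$. The Lipschitz bounds for $\psi_{z^1}$, $\psi_x$ and $\Phi_x$ extend the resulting estimate to all $\theta$, with an extra error of at most $\gamma/100$.

\paragraph{Conclusion:} By Markov's inequality, $z^0$ is $\gamma$-close to $x$ with probability at least $0.99$, and $z^1$ $(\gamma/10)$-matches $(x,y)$ with probability at least $0.99$. By Theorem~\ref{thm:close}, the output of the algorithm in experiment 0 is within $O(\epsilon)$ of $f(x)$ with probability at least $0.98$. By Lemma~\ref{lem:poly}, the same event has probability at least $0.97$ in experiment 1. There the output is also within $\epsilon$ of $f(z^1)$ with probability at least $0.999$. So with probability at least $0.95$, the profile $z^1$ $(\gamma/10)$-matches $(x,y)$ and $z^1\approx x$. Any $z$ that $\gamma$-matches $(x,y)$ is then $2\gamma$-close to $z^1$, and Theorem~\ref{thm:close} gives $z\approx z^1$.
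\end{proof}

\section{An Algorithm for Tractable Statistics}\label{sec:alg}

It remains to find a matching profile from a linear sketch. First hash the universe into $[200m^2]$ with a pairwise independent function. This is a linear map, it costs $O(\log(nm))$ bits, and it preserves the profile except with probability $0.005$. So we may assume that $n=200m^2$.

Let $\gamma\le L^{-C}$, $\beta=\gamma^3$ and $K=K(\gamma)$, and let $\Theta$ be the grid from the last proof. Recall that a row of CountSketch hashes the labels into buckets and stores a signed sum for each bucket, using pairwise independent buckets and signs. Its estimate of $x_i$ is the content of the bucket of $i$, multiplied by the sign of $i$.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon
Store $|x|$.\;
For each $t\in\{1,\frac12,\dots,2^{-L-1}\}$, store $\lceil\gamma^{-3}\rceil$ independent counters $Z=\sum_i\xi_ix_i$, where the $\xi_i$ are independent Poisson variables of mean $t$.\;
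For each $p\in\{1,\frac12,\dots,2^{-L}\}$, put each label in $S_p$ independently with probability $p$. Store a CountSketch of $x$ restricted to $S_p$, with $CL$ rows and $B=\lceil K^2\gamma^{-7}\rceil$ buckets.\;
\caption{Universal-Sketch$(x,\gamma)$}
\end{algorithm}

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon
Find a profile $x^*$ with sum $|x|$ such that, for all $t$ and all $\theta\in\Theta$, the average of $\e(\theta Z)$ over the counters for $t$ is within $\gamma/10^4$ of $\exp(-t\psi_{x^*}(\theta))$.\;
Draw $\zeta\in[1,2]$ uniformly and put $a(v)=4K\zeta\|v\|_{x^*}^2$. For $v\ne0$, let $p(v)=1$ if $a(v)>1/K$, and otherwise let $p(v)$ be $a(v)$ rounded up to a power of two. Let $p(0)=0$.\;
For each $p$ and $i\in S_p$, let $\hat x_{ip}$ be the row estimate of $x_i$ with the least median $\|\cdot\|_{x^*}$-distance to all row estimates. If $p(\hat x_{ip})=p$, put $1/p$ copies of $\hat x_{ip}$ in $\hat y$.\;
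Output any profile $\tilde x$ that $(\gamma/3)$-matches $(x^*,\hat y)$. If a search fails, output the empty profile.\;
\caption{Decode$(\gamma)$}
\end{algorithm}

\begin{thm}\label{thm:sketch}
Universal-Sketch can be implemented with $\gamma^{-O(1)}+O(\log n)$ bits. For every $x$, the output of Decode can be coupled with a random $K$-plan for $x$ and its resample $y$, so that $\tilde x$ $\gamma$-matches $(x,y)$ with probability at least $0.9$.
\end{thm}

\begin{proof}
We first use full randomness. Below, ``likely'' means with failure probability at most $0.005$.

\emph{Step 1.} We have $\E\,\e(\theta Z)=\exp(-t\psi_x(\theta))$. By Hoeffding's inequality and a union bound, it is likely that $x$ itself passes the test, so that $x^*$ exists. Fix $\theta\in\Theta$ and let $\Delta=\psi_{x^*}(\theta)-\psi_x(\theta)$. For $t\le1/\Phi_x(\theta)$ we have $|\exp(-t\psi_x(\theta))|\ge1/2$, and hence $|1-\exp(-t\Delta)|\le4\gamma/10^4$. If also $|t\Delta|\le1/2$, this implies $|t\Delta|\le8\gamma/10^4$. The smallest $t$ has $|t\Delta|\le1/2$, since $|\Delta|\le4m$. By repeated doubling, the stronger bound holds up to the largest $t\le1/\Phi_x(\theta)$. Using the Lipschitz bounds between grid points, we obtain
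\begin{equation}\label{eq:star}
|\psi_{x^*}-\psi_x|\le(\gamma/100)\Phi_x .
\end{equation}

\emph{Step 2.} By~\eqref{eq:star}, the squared norms of $x$ and $x^*$ agree within a factor of $2$. So $p_i=p(x_i)$ is a $K$-plan for $x$. It is independent of the sets $S_p$. Let $y$ contain $1/p_i$ copies of $x_i$ whenever $i\in S_{p_i}$. This is a resample of the plan.

\emph{Step 3.} Let $c_i$ be the lifts of the entries of $x$ from Lemma~\ref{lem:frame}(a). By Markov's inequality, it is likely that $\sum_{i\in S_p}|c_i|_r^2=O^*(p)$ for all $p$. The error of a row estimate is a signed sum of colliding entries. It therefore has a lift of expected squared length $O^*(p/B)$. By Lemma~\ref{lem:frame}(c) and a Chernoff bound, it is likely that for all $p$ and all $i\in S_p$, two thirds of the rows have error of norm $O^*(\sqrt{p/B})$. The median rule loses a factor of at most $3$, so
$$\|\hat x_{ip}-x_i\|_{x^*}\le\beta\sqrt p/K .$$

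Every $v$ with $p(v)=p$ has $\|v\|_{x^*}\ge\sqrt p/(4K)$. So if either $x_i$ or $\hat x_{ip}$ has rate $p$, their distance is at most $5\beta\|x_i\|_{x^*}$. If exactly one of them has rate $p$, then $a(x_i)$ is within a factor $1+O(\beta)$ of a power of two. Let $\chi_i$ be the indicator of this last condition. It has probability $O(\beta)$ over $\zeta$ and is independent of the sets $S_p$. Matching $\hat x_{ip}$ with $x_i$ where possible, we get
$$W_{x^*}(y,\hat y)^2\le\sum_p\sum_{i\in S_p}\frac{\|x_i\|_{x^*}^2}p\,(25\beta^2+4\chi_i).$$
The right side has expectation $O^*(\beta)$. So it is likely that $W_x(y,\hat y)\le\gamma/100$.

\emph{Step 4.} By Theorem~\ref{thm:resample}, applied to a constant statistic, some profile $(\gamma/10)$-matches $(x,y)$ with probability at least $0.95$. By~\eqref{eq:star} and Step 3, that profile $(\gamma/3)$-matches $(x^*,\hat y)$, so the search succeeds. For the same reasons, every profile that $(\gamma/3)$-matches $(x^*,\hat y)$ also $\gamma$-matches $(x,y)$.

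\emph{Space.} Generate the Poisson variables with error $(\gamma/m)^{C}$ in total variation, truncating their tails. The final value of each counter then has $O(\log(m/\gamma))$ bits. We store the counters modulo a number with that many bits, so intermediate values do not matter.

We remove the full randomness by the method of Indyk~\cite{I06}. The Poisson counters can be computed in $\gamma^{-O(1)}$ space by scanning the labels in order, reading the random bits of each label once. For fixed $x^*$ and $\zeta$, the same holds for the sums over $S_p$ in Step 3, to sufficient precision, and for the list of labels in the resample. This list has expected length $O^*(K^2)$, and we abort if it is $1000$ times longer. Nisan's generator~\cite{N92} with a seed of $\gamma^{-O(1)}$ bits changes the law of the final state of such a computation by at most $0.001$. We use one seed for the Poisson variables and an independent seed for the sets $S_p$. The failure probabilities sum to less than $0.1$.
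\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\gamma=s^{-C}$. Neither algorithm depends on $f$ or $\epsilon$. By Theorems~\ref{thm:sketch} and~\ref{thm:resample}, $\tilde x\approx x$ with probability at least $0.85$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeroone}]
Clearly (iii) implies (ii), and (ii) implies (i). Assume (i) and fix $k$. Then $f$ is $(L^{O(1)},L^{-k}/C)$-streamable for relative error, and Theorem~\ref{thm:resample} gives (iv). Finally, assume (iv). By Theorem~\ref{thm:sketch} with $\gamma=L^{-t}$, the value $f(\tilde x)$ is a $(1\pm L^{-k})$-approximation with probability at least $0.7$. This gives (iii).
\end{proof}

\section{Universality for Sliding Windows}\label{sec:window}

The sketch above cannot be maintained over a sliding window, since even $|x|$ cannot. However, expiration gives stronger lower bounds, so a coarser summary suffices. Fix an $(s,\epsilon)$-window-streamable $f$, amplify its algorithm as before, and put $u=10^6s$. We may assume that $m\ge2u$, since otherwise we can store the hashed window. Lemma~\ref{lem:reservoir} still applies, because a whole stream may arrive in one time step.

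\begin{lem}\label{lem:expire}
Let $a_1,\dots,a_u$ be non-negative integer vectors with $\sum_ja_j\le x$ coordinatewise, where $|x|\le m$. Then $x\approx x-a_j$ for at least $99\%$ of the $j$.
\end{lem}

\begin{proof}
Draw $X,\iota$ as in Lemma~\ref{lem:hide} with one player, and insert $a_j$ at time $2j-1+X_j$. The transcript is the state at time $2u$. At time $m+2\iota-1$, insert $x-\sum_{j\ge\iota}a_j$. The window never holds more than $|x|$ elements. It ends as $x$ in mode 1 and as $x-a_\iota$ in mode 0. The average distance between the output laws is at most $0.003$, and we apply Markov's inequality.
\end{proof}

Let $H_x(v)=1+\sum_i\min(1,x_i/v)^2$. This function is non-increasing in $v$, while $v^2H_x(v)$ is non-decreasing. The $k$th largest entry of $x$ has $H_x\ge k$, so $\sum_i1/H_x(x_i)=O(L)$.

\begin{lem}\label{lem:remove}
Let $x=w\uplus A\in\Pm$ and $\gamma\le s^{-C}$. If $\sum_{v\in A}1/H_x(v)\le\gamma$, then $x\approx w$.
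\end{lem}

\begin{proof}
The two monotonicity properties give $\min(1,v/v')^2\le H_x(v')/H_x(v)$. Summing over $v\in A$ shows that $H_w\ge H_x/2$.

Let $r_j$ be the number of entries of $w$ that are at least $b_j=2^j$, for those $j\ge0$ with $r_j>0$. Put $R_j=\lfloor r_j/(2Lu)\rfloor$. Going through $j$ in decreasing order, choose $uR_j$ entries of size at least $2^j$, with no entry chosen twice. Divide them into $u$ blocks, each with $R_j$ entries for every $j$. Let $a_k$ be the vector whose subtraction lowers each entry of block $k$ to its value $2^j$. Applying Lemma~\ref{lem:expire} to both $w$ and $x$, we find a profile $w'$ with $w\approx w'\uplus[R]$ and $x\approx w'\uplus A\uplus[R]$.

Let $v\in A$. We have $H_w(v)\ge2$ and $\sum_i\min(w_i,v)^2\le4\sum_{j:2^j\le v}4^jr_j$. So some $j$ with $2^j\le v$ has $(v/2^j)^2/r_j=O^*(1/H_x(v))$. Write $v$ as $\lfloor v/2^j\rfloor2^j$ plus distinct smaller powers of two. Since $r_l\ge r_j$ for $l\le j$, this gives a lift $c_v$ with $|c_v|_r^2=O^*(1/H_x(v))$. These lifts satisfy~\eqref{eq:cap}. With $\Delta=\sum_{v\in A}c_v$, Lemma~\ref{lem:reservoir} gives $w'\uplus A\uplus[R]\approx w'\uplus[R+\Delta]$. Finally $u\Delta\le R$, so Lemma~\ref{lem:expire}, applied to $u$ disjoint copies of $[\Delta]$, gives $w'\uplus[R+\Delta]\approx w'\uplus[R]$.
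\end{proof}

Our only streaming primitive is the smooth histogram of Braverman and Ostrovsky~\cite{BO07}, used in the timestamp-based model as in~\cite{BOR14}. It gives a $(1\pm\beta)$-approximation of the $\ell_2$ norm of the window, with failure probability $\delta$, in space polynomial in $1/\beta$ and $\log(nm/\delta)$.

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Hash the universe as in Section~\ref{sec:alg}. Let $\gamma=s^{-C}$ and $\beta=\gamma^5$. For each $p\in\{1,\frac12,\dots,2^{-L-7}\}$ we maintain two structures, using pairwise independent sampling and hashing.
\begin{enumerate}
\item Take $CL$ independent samples of the labels at rate $p$, and keep a smooth histogram for each.
\item Take one more sample $S_p$ at rate $p$. In each of $CL$ independent rows, hash it into $\lceil\gamma^{-25}\rceil$ buckets and keep a smooth histogram for each bucket.
\end{enumerate}
This takes $s^{O(1)}$ bits, and we may make it likely that all histograms have relative error at most $\beta$.

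\emph{Estimating $H_x$.} Let $Z$ be the squared $\ell_2$ norm of a sample at rate $p$, and let $Y$ be the sum of $\min(1,x_i/v)^2$ over the sample. Then $\min(1,Z/v^2)\le Y\le Z/v^2$. Also, $Y$ has mean $p(H_x(v)-1)$ and variance at most its mean. If this mean is at most $0.01$, then $\Pr[Z\ge v^2/2]\le0.02$. If it is at least $100$, then $\Pr[Z\le2v^2]\le0.02$. Let $1/\hat H(v)$ be the least rate at which most estimates in the first structure are at least $v$, or $1$ if there is no such rate. It is likely that $\hat H(v)$ is within a constant factor of $H_x(v)$ for all $v\in[m]$.

\emph{Classes.} Draw $\zeta\in[0,1]$ uniformly. The \emph{classes} are the intervals $[(1+\gamma)^{k-\zeta},(1+\gamma)^{k+1-\zeta})$ that meet $[m]$. There are $O(L/\gamma)$ of them, and we name each by its least integer $v$. Let $N_v\le H_x(v)$ be the number of entries in class $v$, and let $\bar x$ consist of $N_v$ copies of each $v$. Since $u(x-\bar x)\le x$, Lemma~\ref{lem:expire} gives $x\approx\bar x$.

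Call an entry \emph{borderline} if it is within a factor $1+10\beta$ of an endpoint of a class. This has probability $O(\beta/\gamma)$. So it is likely that the sum of $1/H_x(x_i)$ over the borderline entries is $O^*(\gamma^4)$. Then each interval $[v/2,2v]$ contains $O^*(\gamma^4)H_x(v)$ borderline entries.

\emph{Counting a class.} For class $v$, let $p$ be $\min(1,\gamma^{-10}/\hat H(v))$ rounded up to a power of two. By Markov's inequality, it is likely that $\sum_{i\in S_p}\min(x_i,v)^2\le\gamma^{-12}v^2$ for all classes. Then, for $i\in S_p$, the other labels in its bucket have $\ell_2$ norm less than $\beta v$ with probability at least $1/2$ in each row. Let $\hat x_i$ be the least estimate among the buckets of $i$. It is likely that, for all classes and all $i\in S_p$,
$$(1-\beta)x_i\le\hat x_i\le(1+\beta)(x_i+\beta v).$$
So $\hat x_i$ lies in class $v$ exactly when $x_i$ does, except for borderline entries in $[v/2,2v]$.

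Let $\hat N_v$ be $1/p$ times the number of $i\in S_p$ with $\hat x_i$ in class $v$. It lies between the rescaled sample counts of two fixed sets, each of size $N_v\pm O^*(\gamma^4)H_x(v)$. These counts have standard deviation $O(\gamma^5H_x(v))$. By Chebyshev's inequality, it is likely that $|\hat N_v-N_v|\le\gamma^3H_x(v)$ for all classes.

\emph{Output.} Let $\tilde x$ contain $\max(0,\lceil\hat N_v-C\gamma^3\hat H(v)\rceil)$ copies of each $v$. Then $\tilde x\subseteq\bar x$, and only $O(\gamma^3H_x(v))$ copies of $v$ are missing. Since $H_{\bar x}\ge H_x/4$, the sum of $1/H_{\bar x}(v)$ over the missing entries is $O^*(\gamma^2)\le\gamma$. By Lemma~\ref{lem:remove}, $\tilde x\approx\bar x\approx x$.
\end{proof}

\end{document}
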